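\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\PP{{\mathbf P}}
\def\DD{{\mathbf D}}
\def\M{{\mathcal M}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\PGL{\mathrm{PGL}}
\def\g{{\mathfrak g}}
\def\s{{\mathfrak s}}
\def\sll{{\mathfrak{sl}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Finiteness theorems for exceptional superelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$ and let $\ell$ be a prime. Call a separable complex polynomial $f$ of degree $n$ admissible if it has $n-1$ distinct critical values and they are not permuted by multiplication by any $c\ne1$. We prove that if $\ell>n^3$, then the Jacobian of $y^\ell=f(x)$ has endomorphism ring $\Z[\zeta_\ell]$ for all but finitely many admissible $f$, counted up to scaling and affine substitution. In particular, the Hodge locus of this $(n-2)$-dimensional family is not Zariski dense, as Pink's conjecture predicts. If $\ell>n^5$, then over number fields of bounded degree only finitely many pairs of inequivalent admissible polynomials have isogenous Jacobians. No assumption is made on Galois groups.
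\end{abstract}

\maketitle

\section{Definitions and statements}

Throughout, $n\ge4$ is an integer, $\ell>n$ is a prime, $\zeta$ is a primitive $\ell$th root of unity and $E=\Q(\zeta)$. Homomorphisms and isogenies of abelian varieties are taken over an algebraic closure of the ground field, and $\End^0=\End\otimes\Q$.

Let $f$ be a separable polynomial of degree $n$ over a field of characteristic zero. The smooth projective curve $C_{f,\ell}$ with affine equation $y^\ell=f(x)$ has genus $g=(n-1)(\ell-1)/2$. Its automorphism $\delta:(x,y)\mapsto(x,\zeta y)$ embeds $\Z[\zeta]$ in the endomorphism ring of the Jacobian $J(C_{f,\ell})$. We call $f$ and $h$ \emph{equivalent} if $h(x)=cf(c'x+c'')$ over an algebraic closure. Equivalent polynomials give isomorphic curves.

Zarhin proved that $\End(J(C_{f,\ell}))=\Z[\zeta]$ when the Galois group of $f$ is large \cite{Z2,Z3}. He also proved that $\Hom(J(C_{f,\ell}),J(C_{h,\ell}))=0$ when, over a field containing $\zeta$, both Galois groups are doubly transitive and the splitting fields are linearly disjoint \cite{Z1}. The polynomials that fail such hypotheses are Zariski dense. For large $\ell$ we replace these hypotheses by the following open condition, at the cost of finitely many exceptions.

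\begin{defn}
A separable polynomial $f$ of degree $n$ is \emph{admissible} if it has $n-1$ distinct critical values and the set of these values is not stable under multiplication by any $c\ne1$.
\end{defn}

For example, every separable trinomial $x^n+ax+a'$ with $aa'\ne0$ is admissible, because its critical values are distinct and have nonzero sum. Some condition is needed, since the curves attached to even or odd polynomials have extra automorphisms.

\begin{thm}[Main Theorem]\label{main}
\ 
\begin{enumerate}
\item[(i)] Let $\ell>n^3$. Outside finitely many equivalence classes, every admissible $f\in\C[x]$ of degree $n$ satisfies
$$\End(J(C_{f,\ell}))=\Z[\zeta],$$
and the derived Hodge group of $J(C_{f,\ell})$ is the full special unitary group of the $E$-vector space $H^1(C_{f,\ell},\Q)$.
\item[(ii)] Let $\ell>n^5$. Consider the pairs of inequivalent admissible $f,h\in\C[x]$ of degree $n$ for which $J(C_{f,\ell})$ and $J(C_{h,\ell})$ are isogenous. Up to equivalence, all such $f$ and $h$ have algebraic coefficients, and for each $D$ only finitely many such pairs are defined over number fields of degree at most $D$.
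\end{enumerate}
\end{thm}

The Jacobians in (i) are simple, so we obtain the following.

\begin{cor}
Let $n\ge n'\ge4$, $\ell>n^5$ and $D\ge1$. There is a finite set of equivalence classes outside which
$$\Hom(J(C_{f,\ell}),J(C_{h,\ell}))=0$$
for all inequivalent admissible $f,h$ of degrees $n,n'$ over number fields of degree at most $D$. If $n\ne n'$, the same holds for complex $f$ and $h$.
\end{cor}

\begin{rem}
By (i), the Hodge locus of the family of all $C_{f,\ell}$ lies in an explicit hypersurface together with a finite set. This proves Pink's conjecture \cite{Pi} for this subvariety of the moduli space of abelian varieties. The positive-dimensional part of atypical Hodge loci is treated in general in \cite{BKU}, and the difficulty here lies in the isolated points. Earlier finiteness theorems for such points mostly concern one-parameter families, and assume bounded degree \cite{CT}, a suitable degeneration \cite{DO} or an asymmetry \cite{Or}; see the survey \cite{Da}. Our family has $n-2$ parameters, and its Jacobians never degenerate.

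The Zilber--Pink conjecture predicts that the bound $D$ in (ii) is unnecessary. We do not prove this, and we do not determine the exceptional sets.
\end{rem}

\begin{rem}
The proof of (i) follows the Pila--Zannier strategy, and its main ingredient is the height bound of Theorem \ref{height}. Deriving a height inequality from a semipositive form and functional transcendence is modelled on \cite{GH}. The use of CM abelian varieties to bound heights of Hodge structures of rank one comes from \cite{PST}. The proof of (ii) adapts the $p$-adic period maps of Lawrence and Venkatesh \cite{LV}, including their use of primes of large residue degree. Our condition on critical values appears in Katz's work on Mellin transforms \cite[Ch.~17]{K2}.
\end{rem}

Section \ref{stat} states a theorem on monodromy and a theorem on heights. Section \ref{per} deals with period maps. We deduce Theorem \ref{main} in Section \ref{pf}, and prove the two auxiliary theorems in Sections \ref{mon} and \ref{ht}.

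\section{Monodromy and heights: statements}\label{stat}

From now on $\ell>n^3$. Put $d=n-1$ and $b=n-2$. Let $M$ be the $\Q$-variety of tuples $s=(a_1,\dots,a_n)$ of distinct numbers with $a_1=0$ and $a_2=1$. It has dimension $b$. Put $f_s=\prod(x-a_i)$ and $J_s=J(C_{f_s,\ell})$. Every equivalence class contains at least one and only finitely many $f_s$. Let $U\subset M$ be the open set where $f_s$ is admissible.

The de Rham bundle $H=H^1_{\rm dR}(J/M)$ is the direct sum of flat subbundles $H_j$ of rank $d$, indexed by $j\in(\Z/\ell)^*$, where $\delta$ acts on $H_j$ by $\zeta^{-j}$. For $0<j<\ell$ the Hodge subbundle $F_j\subset H_j$ has the basis
$$x^i\,dx/y^j,\qquad 0\le i<r_j:=\lfloor nj/\ell\rfloor .$$
The polarization makes $H_j$ dual to $H_{-j}$, and $F_{-j}$ is the annihilator of $F_j$. Put
$$I=\{j\mid r_j=1\},\qquad m=\#I\ge\lfloor\ell/n\rfloor\ge n^2 .$$
The elements of $I$ lie between $0$ and $\ell/2$.

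\begin{rem}\label{mult}
The set $\{j\mid r_jr_{-j}=0\}$ is $\{\pm1,\dots,\pm q\}$, where $q=\lfloor\ell/n\rfloor$. The sum of the squares of its elements is $q(q+1)(2q+1)/3$, which is prime to $\ell$. Hence any $a\in(\Z/\ell)^*$ that preserves this set equals $\pm1$.
\end{rem}

\begin{lem}\label{good}
If $K$ is a discretely valued field of characteristic zero and $s\in M(K)$, then $J_s$ has potentially good reduction.
\end{lem}

\begin{proof}
We may assume that $K$ is complete, that $\zeta\in K$ and that the reduction is semistable. Let $X$ be the cocharacter group of its toric part. This is a $\Z[\zeta]$-module, and Raynaud's uniformization embeds $X\otimes\bar K$ equivariantly in $\mathrm{Lie}(J_s)\otimes\bar K$. If $X\ne0$, then every primitive $\ell$th root of unity is an eigenvalue of $\delta$ on $\mathrm{Lie}(J_s)$. This contradicts $r_1=0$.
\end{proof}

Let $\mathcal A$ be the moduli scheme of principally polarized $g$-dimensional abelian varieties with level $3$ structure, viewed as a smooth scheme over $\Z[1/3]$. Let $S\to U$ be the finite \'etale cover of level $3$ structures on $J$. By Lemma \ref{good}, the image of $S$ in $\mathcal A_\Q$ has proper closure. We fix a smooth projective compactification $\bar S$ over $\Q$ to which $S\to\mathcal A$ extends. Then $J$, $H_j$ and $F_j$ extend to $\bar S$.

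For $s\in M(\C)$ let $\s(s)$ be the special unitary Lie algebra of $H^1(J_s,\Q)$. It is defined over $\Q$, and
$$\s(s)\otimes\C=\bigoplus_{0<j<\ell/2}\sll(H_j(s)).$$
Since $d\ge3$, the $H_j(s)$ are pairwise non-isomorphic irreducible modules. So the commutant of $\s(s)$ is $E$.

\begin{lem}\label{lie}
Let $\g\subset\bigoplus_{i=1}^k\s(s_i)$ be a semisimple $\Q$-subalgebra that is also a Hodge substructure. Suppose that for each $i$ it acts irreducibly on $H_j(s_i)$ for some $j\in I$. Then $\g$ maps onto each $\s(s_i)$, and it is the product of its distinct quotients of this form.

If the projections to $\s(s_i)$ and $\s(s_{i'})$ have the same kernel, then the resulting isomorphism between them respects the index $j$. For $j\in I$ it is induced by an isomorphism $H_j(s_i)\to H_j(s_{i'})$ that preserves $F_j$.
\end{lem}

\begin{proof}
An irreducible semisimple subalgebra of $\sll_d$ that is normalized by a projector of rank one equals $\sll_d$ (Kostant; see \cite[Ch.~1]{K1}). Applying this to the Hodge projector, we see that $\g_\C$ maps onto one factor $\sll(H_j(s_i))$. By Galois conjugation it maps onto all of them.

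Suppose that the projections indexed by $(i,j)$ and $(i',aj)$ have the same kernel. By Galois conjugation this holds for every $j$. The resulting isomorphisms respect the Hodge gradings, so $r_jr_{-j}=r_{aj}r_{-aj}$ for all $j$. Thus $a=\pm1$ by Remark \ref{mult}. As $\g_\C$ is the product of its distinct simple quotients, all assertions but the last follow.

Finally, an isomorphism between algebras $\sll_d$ is induced by a linear isomorphism or by a duality. A duality exchanges the Hodge numbers $(1,d-1)$ and $(d-1,1)$, so it cannot occur for $j\in I$.
\end{proof}

Let $Y$ be a smooth irreducible complex variety and let $u_1,\dots,u_k:Y\to M$ be morphisms. Their \emph{monodromy algebra} is the Lie algebra of the Zariski closure of the monodromy group of $\bigoplus u_i^*H^1(J,\Q)$. By theorems of Deligne and Andr\'e \cite{An}, it is semisimple and is a Hodge substructure of $\bigoplus\s(u_i(y))$ at every $y\in Y$.

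\begin{defn}
A morphism $u:Y\to M$ is \emph{full} if its monodromy algebra is $\s$. Two full morphisms are \emph{linked} if their monodromy algebra is the graph of an isomorphism.
\end{defn}

\begin{thm}\label{mono}
\ 
\begin{enumerate}
\item[(i)] Every nonconstant morphism $u:Y\to U$ is full.
\item[(ii)] Let $\ell>n^5$. If nonconstant morphisms $u,u':Y\to U$ are linked, then $f_{u(y)}$ and $f_{u'(y)}$ are equivalent for all $y\in Y$.
\end{enumerate}
\end{thm}

Call an endomorphism $\alpha$ of $J_s$ \emph{extra} if it commutes with $\delta$, is fixed by the Rosati involution $\dagger$ and does not lie in $E$. It is then semisimple with totally real eigenvalues. It is not a scalar on any $H_j$, since $H_j$ is obtained from the $E$-vector space $H^1(J_s,\Q)$ by extension of scalars. We write $h_F$ for the stable Faltings height. Implied constants may depend on $n$ and $\ell$.

\begin{thm}\label{height}
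Let $\epsilon>0$, $N\ge2$ and $s\in U(\bar\Q)$. Suppose that $J_s$ has an extra endomorphism whose eigenvalues have absolute value at most $N$. Then
$$h_F(J_s)\ll_\epsilon N^\epsilon .$$
\end{thm}

\section{Period maps}\label{per}

Let $u_1,\dots,u_k:Y\to M$ be as above and let $y\in Y$. Parallel transport of the lines $u_i^*F_j$, for $j\in I$, defines the local \emph{period map}
$$\Phi:(Y,y)\longrightarrow\PP=\prod_{i=1}^k\prod_{j\in I}\PP(H_j(u_i(y)))\cong(\PP^b)^{km}.$$

\begin{lem}\label{AS}
Suppose that the $u_i$ are full and that no two of them are linked. Let $B\subset\PP$ be a closed algebraic subset of codimension at least $\dim Y$. Then the ideal of $\Phi^{-1}(B)$ in the completed local ring $\hat{\mathcal O}_{Y,y}$ contains a nonzero element of the algebraic local ring $\mathcal O_{Y,y}$.
\end{lem}

\begin{proof}
We use the following Ax--Schanuel theorem \cite[Theorem A]{BCFN}. Let $P\to Y$ be a principal bundle under a semisimple group $G$, with a flat connection whose Galois group is $G$. Let $V\subset P$ be an irreducible subvariety, and let $\mathcal V$ be an irreducible analytic subset of the intersection of $V$ with a horizontal leaf. If $\dim V<\dim\mathcal V+\dim G$, then $\mathcal V$ projects into a proper subvariety of $Y$.

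Take $G=\PGL_d^{km}$, and let $P$ be the bundle of projective frames of the $u_i^*H_j$ with $j\in I$. By Lemma \ref{lie} the monodromy group is Zariski dense in $G$, so the Galois group is $G$. The lines $F_j$ define an equivariant map $P\to\PP$. The preimage of $B$ has dimension at most $\dim G$. Hence each positive-dimensional component of the germ $\Phi^{-1}(B)$ lies in a proper subvariety of $Y$. The same is true of a point, because $\dim Y>0$. Now apply the analytic Nullstellensatz.
\end{proof}

The conclusion of Lemma \ref{AS} concerns only formal solutions of an algebraic connection. It therefore carries over to $\C_p$ through any field isomorphism $\C_p\cong\C$.

\begin{cor}\label{disc}
Let $\Delta\to U$ be a nonconstant holomorphic map from a disc. Then the image of its period map $\Delta\to(\PP^b)^m$ lies in no closed algebraic subset of codimension at least $b$.
\end{cor}

\begin{proof}
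Let $Y$ be the smooth locus of the Zariski closure of the image of $\Delta$. Its inclusion in $U$ is full by Theorem \ref{mono}(i), and $\dim Y\le b$. Apply Lemma \ref{AS}.
\end{proof}

\section{Proof of Main Theorem}\label{pf}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\Sigma$ be the set of $s\in U(\C)$ for which the centralizer of $E$ in $\End^0(J_s)$ is larger than $E$. If $s\notin\Sigma$, then the Hodge group acts irreducibly on every $H_j$. By Lemma \ref{lie} its derived Lie algebra is $\s(s)$. Hence $\End^0(J_s)=E$ and $\End(J_s)=\Z[\zeta]$. So we must show that $\Sigma$ is finite.

\emph{Step 1: the points of $\Sigma$ are algebraic.} Let $Y$ be the smooth locus of the smallest $\bar\Q$-subvariety of $U$ through $s$. The endomorphisms of $J_s$ extend over a finite cover of $Y$, so they commute with its monodromy algebra. If $\dim Y>0$, this algebra is $\s$ by Theorem \ref{mono}(i), and so $s\notin\Sigma$.

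\emph{Step 2: Galois orbits are large.} Let $s\in\Sigma$ and $D=[\Q(s):\Q]$. By Masser and W\"ustholz \cite{MW}, the discriminant of $\End(J_s)$ for the Rosati trace form is $\ll\max(D,h_F(J_s))^{O(1)}$. By Minkowski's second theorem, $\End^0(J_s)$ is spanned by endomorphisms whose norms obey a bound of the same shape. Summing one of them over its conjugates by the powers of $\delta$, we obtain such an endomorphism $\beta\notin E$ that commutes with $\delta$. One of
$$\beta+\beta^\dagger,\qquad(\delta-\delta^{-1})(\beta-\beta^\dagger)$$
is extra. Thus Theorem \ref{height} applies with $N\ll\max(D,h_F(J_s))^\kappa$, where $\kappa$ is independent of $s$. Taking $\epsilon=1/(2\kappa)$, we get
\begin{equation}\label{LGO}
N\ll D^{2\kappa},\qquad h_F(J_s)\ll D .
\end{equation}

\emph{Step 3: counting.} Cover $\bar S(\C)$ by finitely many closed coordinate balls $\mathcal B$, and trivialize $H^1(J,\Z)$ near each of them. Let $Z_{\mathcal B}$ be the set of pairs
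$$(\alpha,z)\in\mathrm{Mat}_{2g}(\R)\times(\mathcal B\cap S(\C))$$
such that $\alpha$ commutes with $\delta$ and, for every $j\in I$, is not a scalar on $H_j$ and preserves $F_j(z)$. This set is definable in $\R_{\rm an}$.

On $\mathcal B$ the Hodge norm is comparable with the coordinate norm, by compactness. Therefore the Galois conjugates of $s$ and of its extra endomorphism give $\gg D$ points $(\alpha,z)$ of some $Z_{\mathcal B}$, with distinct $z$ and with $\alpha$ integral of height $\ll D^{2\kappa}$.

The Habegger--Pila counting theorem \cite[Corollary 7.2]{HP} says the following. For each $\epsilon>0$ there is a constant $c$ with this property: if more than $cX^\epsilon$ values of $z$ occur with a rational $\alpha$ of height at most $X$, then $Z_{\mathcal B}$ contains a real analytic arc $(\alpha(t),z(t))$ with $\alpha(t)$ semialgebraic and $z(t)$ nonconstant. So such an arc exists if $D$ is large.

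The matrices $\alpha(t)$ lie in a complex algebraic set of dimension at most $1$. Each of them fixes a subset of $(\PP^b)^m$ of codimension at least $m$. Hence the period map sends the arc $z(t)$ into a closed algebraic subset of codimension at least $m-1\ge b$. Complexifying $t$, we contradict Corollary \ref{disc}.

Thus $D$ is bounded on $\Sigma$, and by (\ref{LGO}) so is $h_F(J_s)$. The Northcott property of the Faltings height and Torelli's theorem now show that $\Sigma$ is finite.
\end{proof}

Part (ii) rests on the following local statement.

\begin{thm}\label{padic}
Let $\ell>n^5$, let $p>3$ be a prime that is a primitive root modulo $\ell$, and let $L$ be a finite extension of $\Q_p$. There are only finitely many $(s,s')\in U(L)^2$ such that $f_s$ and $f_{s'}$ are inequivalent and $J_s$ and $J_{s'}$ are isogenous.
\end{thm}

\begin{proof}
Suppose that there is an infinite sequence of such pairs $(s_\nu,s'_\nu)$. We pass to subsequences freely. By symmetry we may assume that the $s_\nu$ are distinct, and by part (i) that $\End^0(J_{s_\nu})=E$. Choose isogenies $\varphi_\nu:J_{s'_\nu}\to J_{s_\nu}$. Each conjugates $\delta$ to a power $\delta^a$ with $r_{aj}=r_j$ for all $j$. By Remark \ref{mult}, and since $r_1\ne r_{-1}$, we have $a=1$.

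The field $L$ has finitely many extensions of each degree. After enlarging it, we may therefore assume that it is Galois over $\Q_p$, that it contains $\zeta$, and that $s_\nu,s'_\nu$ lift to $S(L)$. We use the same letters for the lifts. The $3$-torsion is now rational, so the $\varphi_\nu$ are defined over $L$. By Lemma \ref{good} and Raynaud's criterion, the Jacobians have good reduction. We may assume that both sequences converge in $\bar S(L)$, and that their reductions in $\mathcal A$ do not depend on $\nu$. Call these reductions $\bar A$ and $\bar A'$. A polarized abelian variety has finitely many automorphisms, so we may also assume that the reductions of $\delta$ do not depend on $\nu$.

\emph{Step 1: the variety of conjugates.} Choose $\sigma\in\Gal(L/\Q_p)$ inducing the $p$th power map on the residue field, and put
$$y_\nu=(\sigma^is_\nu,\sigma^is'_\nu)_{0\le i\le\ell-2}\in S^{2\ell-2}(L).$$
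We may assume that all infinite subsequences have the same irreducible Zariski closure $\bar Y$ in $\bar S^{2\ell-2}_{\C_p}$, and that all $y_\nu$ lie in the smooth locus $Y$ of $\bar Y\cap S^{2\ell-2}$. Let $u_i,u'_i:Y\to U$ be the coordinate maps. The $u_i$ are nonconstant.

Group the nonconstant maps among the $u_i,u'_i$ into classes, putting two of them together when they give equivalent polynomials at every point. By hypothesis, $u_i$ and $u'_i$ are never in the same class. Let $k$ be the number of classes, and choose a representative of each. Then $\dim Y\le kb$. By Theorem \ref{mono}, the representatives are full and no two are linked.

\emph{Step 2: the equations.} On a residue disc of $\mathcal A$ the Gauss--Manin connection is trivial. The trivialization identifies the de Rham cohomology of each fibre with the crystalline cohomology of its reduction, compatibly with homomorphisms \cite[\S2]{BO}.

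Put $\DD=H^1_{\rm cris}(\bar A)\otimes\C_p=\bigoplus\DD_j$, where $\delta$ acts on $\DD_j$ by $\zeta^{-j}$. Define $\DD'$ in the same way. The reduction of $J_{\sigma^is_\nu}$ is $\bar A^{(p^i)}$, and the relative Frobenius isogeny identifies its crystalline cohomology, tensored with $\C_p$, with $\DD$. Frobenius commutes with homomorphisms. So, under these identifications, a homomorphism over $L$ and its $\sigma^i$-conjugate act in the same way. In particular, since $\sigma^i(\delta)=\delta^{p^i}$, the space $H_j(\sigma^is_\nu)$ is identified with $\DD_{p^ij}$.

Let $\gamma_{\nu,j}:\DD_j\to\DD'_j$ be the isomorphism induced by $\varphi_\nu$. The isogeny $\sigma^i(\varphi_\nu)$ preserves Hodge filtrations, so
\begin{equation}\label{eqs}
F_j(u'_i(y_\nu))=\gamma_{\nu,p^ij}\,F_j(u_i(y_\nu))\qquad(0\le i\le\ell-2,\ j\in I).
\end{equation}

Let $\Phi(y_\nu)\in\PP=(\PP^b)^{km}$ be the point given by the lines $F_j$ of the $k$ representatives. Two maps in the same class give curves that are isomorphic compatibly with $\delta$. There are finitely many isomorphisms between the polarized reductions, so we may assume that the lines of the two maps differ by linear isomorphisms independent of $\nu$. Thus (\ref{eqs}) is a fixed system of equations in a point of $\PP$ and in $\ell-1$ projective transformations $\gamma_j$. Let $B\subset\PP$ be the Zariski closure of the set of points for which it has a solution $(\gamma_j)$. Then $\Phi(y_\nu)\in B$ for all $\nu$.

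\emph{Step 3: $B$ has codimension at least $kb$.} Each $\gamma_j$ depends on $d^2-1=nb$ parameters.

Suppose first that $k\le m/2$. For each $j\in I$ there is an $i$ with $p^ij\equiv1\pmod\ell$. The corresponding $m$ equations involve only $\gamma_1$, and they concern disjoint sets of factors of $\PP$. For fixed $\gamma_1$ each has codimension $b$. So $B$ has codimension at least $mb-nb\ge kb$.

Suppose next that $k>m/2$. Fix all the transformations and fix $j\in I$. The equations tie the line of each class either to the line of another class or to a constant line. They therefore leave at most $k/2$ lines free. So $B$ has codimension at least $kmb/2-\ell nb$. Since $m\ge n^4\ge16n^2$ and $\ell<n(m+1)$, we have
$$k(m/2-1)\ge n^2(4m-8)\ge n\ell .$$
Hence the codimension is again at least $kb$.

\emph{Step 4: conclusion.} The lines $F_j$ define an analytic map from an affinoid neighbourhood of $\lim y_\nu$ in $\bar Y$ to a product of copies of $\PP(\DD)$ and $\PP(\DD')$. Near each $y_\nu$ this is the period map $\Phi$ of Section \ref{per}. Affinoid algebras are Noetherian, so some infinite subsequence of the $y_\nu$ has an irreducible closure $Z$ in the Zariski topology of the affinoid. Our map sends $Z$ into $B$.

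Apply Lemma \ref{AS} at a point $y_\nu\in Z$. It shows that the germ of $Z$ there lies in a proper algebraic subvariety of $\bar Y$. Since $Z$ is irreducible, all of $Z$ does. This contradicts the choice of $\bar Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $(s,s')\in U(\C)^2$ represent a pair as in the theorem. Let $Y$ be the smooth locus of the smallest $\bar\Q$-subvariety through it, with projections $u,u'$. Suppose that $u$, say, is nonconstant. By Theorem \ref{mono}, $u$ is full, and $u'$ is either constant or full and not linked to $u$. So the monodromy algebra contains $\s\oplus0$. But it must commute with the isogeny, which is impossible. Hence $(s,s')$ is algebraic.

Now choose $p$ as in Theorem \ref{padic}, using Dirichlet's theorem. The splitting fields of the pairs in question have bounded degree, so they all embed in one finite extension $L$ of $\Q_p$. Theorem \ref{padic} shows that the pairs fall into finitely many Galois orbits.
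\end{proof}

\section{Monodromy: proofs}\label{mon}

We treat the exponent $j/\ell$ as a variable $\mu$. For a separable $f$ of degree $n$ let
$$\M_f=\mathrm{coker}\bigl(\mathrm d-\mu\,\mathrm df/f:\ \C(\mu)[x,1/f]\to\C(\mu)[x,1/f]\,dx\bigr).$$
This space has dimension $d$ over $\C(\mu)$. It is spanned by the forms $\eta_i=dx/(x-a_i)$, subject to $\sum\eta_i=0$. It carries the semilinear bijection
$$T:\ w(\mu,x)\,dx\longmapsto w(\mu+1,x)f^{-1}\,dx .$$
These spaces form a bundle $\M$ on $M$, whose Gauss--Manin connection $\nabla$ commutes with $T$. For $i'\ne i$ we have
$$\nabla_{\partial/\partial a_{i'}}\eta_i=\mu\,\frac{\eta_i-\eta_{i'}}{a_i-a_{i'}}.$$
So, in the basis $\eta_1,\dots,\eta_d$,
\begin{equation}\label{KZ}
\nabla=\mathrm d+\mu\,\Omega
\end{equation}
with $\Omega$ independent of $\mu$. Put $\eta=\sum a_i\eta_i$. Differentiating $xf^{-\mu}$ gives $\mu\eta=(1-n\mu)\,dx$.

Setting $\mu=j/\ell$ in (\ref{KZ}) gives the flat bundle $H_j$, because neither $\mu$ nor $n\mu$ is an integer \cite[\S2]{DM}. For $j\in I$ the vector $\eta$ spans $F_j$. The same holds with any prime $\ell'>n^3$ in place of $\ell$. We call the resulting numbers $j/\ell'\in(1/n,2/n)$ \emph{test values}. There are infinitely many of them.

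\begin{lem}\label{mellin}
Let $f=f_s$ and $h=f_{s'}$ be admissible.
\begin{enumerate}
\item[(a)] The only $T$-stable subspaces of $\M_f$ are $0$ and $\M_f$.
\item[(b)] Let $\phi:\M_f\to\M_h$ be a linear isomorphism with $T\phi=c\,\phi T$ for some $c\in\C(\mu)^*$. Then $f$ and $h$ are equivalent. If $h=f$ and $c$ is constant, then $c=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the algebraic Mellin transform \cite{LS}. Identify $\C[\mu]\langle T^{\pm1}\rangle$ with the ring $\mathcal D$ of differential operators on $\mathbf G_m$, by $t=T^{-1}$ and $t\partial_t=\mu$. The cokernel above, taken over $\C[\mu]$, is then the direct image $f_+\mathcal O$ on $\mathbf G_m$.

The monodromy group of the cover $f$ is transitive and generated by transpositions, so it is the symmetric group $\mathbf S_n$. As $f$ is finite, $f_+\mathcal O=\mathcal O\oplus\mathcal N_f$, where $\mathcal N_f$ is the middle extension of the standard representation of $\mathbf S_n$. In particular, $\mathcal N_f$ is simple. The summand $\mathcal O=\C[t^{\pm1}]$ is a torsion $\C[\mu]$-module. Hence $\M_f=\C(\mu)\otimes\mathcal N_f$, and $\mathcal N_f$ embeds in $\M_f$. Every nonzero $\mathcal D$-submodule of $\M_f$ meets $\mathcal N_f$, and therefore contains it. This proves (a), and shows that $\mathcal N_f$ is the only simple submodule.

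For (b), let $\det T$ be the determinant of $T$ in the basis $\eta_1,\dots,\eta_d$. Since $T$ commutes with (\ref{KZ}), we have $\mathrm d\log\det T=\mathrm{tr}\,\Omega$. So $\det T$ is a function on $M$ times a function of $\mu$. Taking determinants in $T\phi=c\,\phi T$, we find that $c^d$ is a constant multiple of $\det\phi(\mu+1)/\det\phi(\mu)$. The divisor of $c$ therefore has degree zero on each coset of $\Z$ in $\C$. Thus $c$ is a constant multiple of $w(\mu+1)/w(\mu)$ for some rational function $w$. Replacing $\phi$ by $\phi/w$, we may assume that $c$ is constant.

Now $\phi$ is an isomorphism of $\mathcal D$-modules $\M_{f/c}\to\M_h$, so $\mathcal N_{f/c}\cong\mathcal N_h$. The covers $f/c$ and $h$ thus have the same critical values. Their monodromy homomorphisms differ by an automorphism of $\mathbf S_n$ that preserves transpositions, and such an automorphism is inner. So the covers are isomorphic, and $f$ and $h$ are equivalent. If $h=f$, then $c$ permutes the critical values of $f$, whence $c=1$.
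\end{proof}

In both parts of Theorem \ref{mono} we may restrict to general curves in $Y$. So let $Y$ be a smooth affine curve with a nowhere vanishing vector field $\partial$. We work with subspaces over the field $\C(Y)(\mu)$. Given finitely many of them, their dimensions, sums and intersections are compatible with specialization at all but finitely many values of $\mu$, and at all but finitely many points of $Y$.

\begin{proof}[Proof of Theorem \ref{mono}(i)]
Passing to a finite \'etale cover, we may assume that the Zariski closure of the monodromy group on $u^*H$ is connected. Let $\mathcal W\subset u^*\M$ be the span of the vectors $\nabla_\partial^i\eta$, $i\ge0$. It has dimension at least $2$, because $\eta\wedge\nabla_\partial\eta$ does not vanish identically at $\mu=0$.

Consider a test value at which $\eta\wedge\nabla_\partial\eta\ne0$. We claim that \emph{the flat subbundle $W$ generated by $\eta$ is irreducible and occurs with multiplicity one}. Indeed, the specialized bundle is a polarized complex variation of Hodge structure with Hodge numbers $(1,d-1)$. By \cite[1.13]{D3} it is a direct sum of terms $W_i\otimes Z_i$, where the $W_i$ are variations with pairwise non-isomorphic irreducible local systems and the $Z_i$ are constant Hodge structures. The line spanned by $\eta$ lies in one term. This line is not flat, so the corresponding $W_i$ has two Hodge types. This forces $\dim Z_i=1$ and proves the claim. It follows that every other flat subbundle of the same rank as $W$ lies in the sum of the remaining terms.

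The translates $T^i\mathcal W$ are $\nabla$-stable and have the same dimension as $\mathcal W$. The sum of those that differ from $\mathcal W$ is already a sum of finitely many of them. Specializing at a suitable test value, we see that this sum meets $\mathcal W$ in $0$. Hence the distinct translates form a direct sum
$$\mathcal W\oplus T\mathcal W\oplus\dots\oplus T^{e-1}\mathcal W,\qquad T^e\mathcal W=\mathcal W .$$
Specialize at a general point of $Y$. By Lemma \ref{mellin}(a), the sum is the whole space. Let $\xi$ be a primitive $e$th root of unity, and let $\phi$ act by $\xi^{-i}$ on $T^i\mathcal W$. Then $T\phi=\xi\phi T$, so $\xi=1$ by Lemma \ref{mellin}(b). Thus $\mathcal W=u^*\M$.

We have shown that the Wronskian $\eta\wedge\nabla_\partial\eta\wedge\dots\wedge\nabla_\partial^{d-1}\eta$ is nonzero. By (\ref{KZ}) it is a polynomial in $\mu$ of degree at most $d(d-1)/2<m$. So it is nonzero at $\mu=j/\ell$ for some $j\in I$. By the claim, $u^*H_j$ is irreducible. Lemma \ref{lie} now shows that $u$ is full.
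\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}(ii)]
Write $\eta'$ for the vector $\eta$ in $u'^*\M$. Let $\mathcal K$ be the largest $\nabla$-stable subspace of $\Hom(u^*\M,u'^*\M)$ on which the linear map $\phi\mapsto\phi(\eta)\wedge\eta'$ vanishes. It is the common kernel of the covariant derivatives of this map of orders less than $d^2$. By (\ref{KZ}), it is therefore the kernel of a matrix with $d^2$ columns whose entries are polynomials in $\mu$ of degree less than $d^2$.

Since $u$ and $u'$ are linked, Lemma \ref{lie} gives, for each $j\in I$, a flat line of isomorphisms $u^*H_j\to u'^*H_j$ that preserve $F_j$. So the maximal minors of our matrix vanish at $m$ values of $\mu$. Their degree is less than $d^4<n^4\le m$, so they vanish identically. Thus
$$0<\dim\mathcal K\le d^2-d+1<d^2-1 .$$

Apply part (i) and Lemma \ref{lie} with the prime $\ell'$ of a test value. At that value, $\Hom(u^*\M,u'^*\M)$ is either irreducible, or the sum of a line spanned by an isomorphism and an irreducible bundle of rank $d^2-1$. Hence, at almost all test values, the second case holds and both $\mathcal K$ and $T\mathcal KT^{-1}$ specialize to that line. It follows that $\mathcal K=T\mathcal KT^{-1}$, and that $\mathcal K$ is spanned by an isomorphism $\phi$. Lemma \ref{mellin}(b) shows that $f_{u(y)}$ and $f_{u'(y)}$ are equivalent for general $y$. Equivalence is a closed condition on $M\times M$, so this holds for all $y$.
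\end{proof}

\section{Heights: proofs}\label{ht}

Let $A$ be a principally polarized abelian variety with good reduction everywhere over a number field $K$, which we enlarge whenever needed. Let $H(A)$ be the first de Rham cohomology of its model over the ring of integers. We give it the Hodge metrics at the infinite places. Let $\omega(A)\subset H(A)$ be the Hodge subbundle. Subspaces and quotients carry the induced lattices and metrics, and $\deg$ denotes the Arakelov degree divided by $[K:\Q]$. Thus $\deg\omega(A)=h_F(A)+O(1)$. We need three known results. Their constants depend on the dimensions involved.

\smallskip
(H1) Every line in $H(A)_K$ has degree $\ll1+|h_F(A)|$. For subspaces of $\omega(A)$ this is Bost's bound for the maximal slope \cite{Bo,Ga}. Passing to annihilators gives it for subspaces of $H(A)/\omega(A)=\omega(A)^\vee$, and hence for all lines in $H(A)_K$.

\smallskip
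(H2) If $A$ has complex multiplication by the maximal order of a CM field $E'$, then $h_F(A)\ll_\epsilon|\mathrm{disc}\,E'|^\epsilon$. This is Tsimerman's consequence \cite[\S3]{Ts} of the averaged Colmez formula. It does not require a principal polarization.

\smallskip
(H3) Let $A,A_1,\dots,A_e$ be as in the first paragraph, with $K\subset\C$, and let
$$\psi:H^1(A,\Z)^{\otimes e}\to\textstyle\bigotimes_iH^1(A_i,\Z)$$
be a morphism of Hodge structures. Then its de Rham realization is defined over a number field, is a Hodge class under every complex embedding, and maps $H(A)^{\otimes e}$ into $\bigotimes H(A_i)$.

The first two assertions of (H3) are Deligne's theorem \cite{D1}. For the third, the $p$-adic realization of $\psi$ is a Galois-equivariant map of lattices, and it corresponds to the de Rham realization under the comparison isomorphism \cite{Bl}. The Breuil--Kisin functor is a tensor functor that recovers $H(A)$ at a place above $p$ from $H^1(A,\Z_p)$, compatibly with this comparison \cite[\S1]{Ki}, \cite[\S2]{KM}. So the de Rham realization is integral at every finite place.

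\begin{lem}\label{eigen}
Let $s$ and $N$ be as in Theorem \ref{height}, and let $\alpha$ be the extra endomorphism. Then every common eigenspace $Q\subset H(J_s)_K$ of $\delta$ and $\alpha$ satisfies $\deg Q\ll_\epsilon N^\epsilon$.
\end{lem}

\begin{proof}
Put $A=J_s$ and $e=\dim Q$. The ring $\Z[\delta,\alpha]$ acts on $Q$ through a character $\chi$. Its values generate a CM field $E'$ with $|\mathrm{disc}\,E'|\le N^{O(1)}$. The corresponding direct summand $V$ of $H^1(A,\Q)$ has dimension $e$ over $E'$.

For $\tau:E'\to\C$ put $p_\tau=\dim V_\tau^{1,0}$. Since $p_\tau+p_{\bar\tau}=e$, there are CM types $\Psi_1,\dots,\Psi_e$ of $E'$ such that each $\tau$ lies in exactly $p_\tau$ of them. The torus $\C^{\Psi_i}/\mathcal O_{E'}$ has a polarization of degree at most $N^{O(1)}$, given by $\mathrm{Tr}(\xi x\bar y)$ for a totally imaginary integer $\xi$ of suitable signs and of size at most $N^{O(1)}$. Dividing by a maximal isotropic subgroup of its kernel gives a principally polarized $A_i$. The ring $a\mathcal O_{E'}$ acts on all the $A_i$ for some positive integer $a\le N^{O(1)}$. An isogeny changes $h_F$ by at most half the logarithm of its degree, so (H2) gives
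\begin{equation}\label{CM}
h_F(A_i)\ll_\epsilon N^\epsilon .
\end{equation}

The lattice
$$\Lambda=\Hom\bigl(H^1(A,\Z)^{\otimes e},\ \textstyle\bigotimes_iH^1(A_i,\Z)\bigr)$$
is a Hodge structure of weight zero, polarized by a unimodular form $\langle\ ,\ \rangle$. Let $\Lambda_0\subset\Lambda$ consist of the alternating maps that intertwine the action of $\beta$ on each factor of the source with that of $\chi(\beta)$ on each factor of the target, for $\beta=\delta,\alpha$. Then
$$\Lambda_0\otimes\Q=\Hom_{E'}\bigl(\textstyle\bigwedge^e_{E'}V,\ H^1(A_1,\Q)\otimes_{E'}\dots\otimes_{E'}H^1(A_e,\Q)\bigr).$$
This is a line over $E'$. By the choice of the $\Psi_i$, it consists of Hodge classes.

We now find a small vector in $\Lambda_0$. After multiplication by $a$, the conditions above present $\Lambda_0$ as the common kernel of $O(1)$ Hodge endomorphisms $\Theta_i$ of $\Lambda$, each of norm at most $N^{O(1)}$. So $\Lambda_0$ is the kernel of the integral self-adjoint operator $\Theta=\sum\Theta_i^\dagger\Theta_i$. The product of the $\lambda-\Theta$ over the nonzero eigenvalues $\lambda$ of $\Theta$ is integral. It equals $a'$ times the orthogonal projector onto $\Lambda_0\otimes\Q$, where $1\le a'\le N^{O(1)}$. As $\Lambda$ is unimodular, this projector maps $\Lambda$ onto the dual lattice of $\Lambda_0$. Hence $\Lambda_0$ has discriminant at most $N^{O(1)}$. The form is positive definite on $\Lambda_0$, so Minkowski's theorem gives a nonzero $\psi\in\Lambda_0$ with $\langle\psi,\psi\rangle\le N^{O(1)}$.

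By (H3), the de Rham realization of $\psi$ is integral. At every infinite place it is a Hodge class, so its squared Hodge norm is $\langle\psi,\psi\rangle$. It maps $\bigwedge^eQ$ isomorphically onto the tensor product of the $\chi$-eigenlines $L_i\subset H(A_i)_K$. The product formula gives
$$\deg Q\le\sum_i\deg L_i+O(\log N).$$
We conclude by (H1) and (\ref{CM}), since $h_F$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Let $\alpha$ be the extra endomorphism and let $j\in I$. The subspace $F_{-j}\subset H_{-j}$ is an $\alpha$-stable hyperplane, and $\alpha$ has at least two eigenvalues on $H_{-j}$. So some eigenspace $Q_j$ of $\alpha$ on $H_{-j}$ lies \emph{entirely} in $F_{-j}$.

Let $\bar Q_j$ be the quotient of $\omega(J_s)$ by its other common eigenspaces. These eigenspaces are orthogonal to $Q_j$ at the infinite places. The projector onto $Q_j$ becomes integral after multiplication by a nonzero algebraic integer whose conjugates are at most $N^{O(1)}$. Hence Lemma \ref{eigen} gives
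\begin{equation}\label{small}
\deg\bar Q_j\le\deg Q_j+O(\log N)\ll_\epsilon N^\epsilon .
\end{equation}
The tuple $z=(s,(\bar Q_j)_{j\in I})$ is a point of the variety $X\to U$ that parametrizes a nonzero quotient of each $F_{-j}$, $j\in I$.

Suppose that the theorem fails. Then there is a sequence of such points $z_\nu$ with $h_F(J_{s_\nu})/N_\nu^\epsilon\to\infty$. We may assume that every infinite subsequence is Zariski dense in one irreducible subvariety $X'\subset X_{\bar\Q}$. It has positive dimension, because the heights are unbounded.

By Gabber's lemma \cite{D2}, after a generically finite base change the family $J$ over $X'$ extends to a semiabelian scheme over a projective model over a ring of integers. Blowing up, we may assume that the generic fibre $\tilde X$ of this model is smooth, and that the tautological quotients extend to locally free quotients $\mathcal Q_j$ of the Hodge bundle $\omega$ on the model. By Lemma \ref{good} the family is abelian over $\tilde X$, so the Hodge metrics are smooth. Put
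$$\mathcal L=\bigotimes_{j\in I}\det\mathcal Q_j .$$
Almost all $z_\nu$ lift to $\tilde X$. The height of such a lift with respect to $\mathcal L$ is $\sum_j\deg\bar Q_j$.

\emph{We claim that $\mathcal L$ is big on $\tilde X$.} Let $K_j$ be the kernel of $F_{-j}\to\mathcal Q_j$, and let $K_j^\perp$ be its orthogonal complement in $F_{-j}$. Let $\beta_j$ be the second fundamental form of $K_j\subset F_{-j}$, and let $\theta$ be the Kodaira--Spencer map. By Griffiths' curvature formula, the Chern form of $\mathcal L$ on a tangent vector $v$ is a positive multiple of
$$\sum_{j\in I}\Bigl(\|\theta(v)|_{K_j^\perp}\|^2+\|\beta_j(v)\|^2\Bigr).$$
So $\mathcal L$ is nef, and it is big unless this form is degenerate everywhere.

Suppose that it is degenerate everywhere. The form is closed, so on an open set where its rank is constant its kernel is tangent to a foliation with complex leaves. We thus obtain a holomorphic disc $\Delta$, with nonconstant image in $X'$, along which all the terms above vanish. Along $\Delta$ each $K_j^\perp$ is parallel for the Chern connection and is killed by $\theta$. It is therefore flat for the Gauss--Manin connection.

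If $\Delta\to U$ were constant, then the $K_j^\perp$ would be constant, and so would $\Delta\to X'$. Hence $\Delta\to U$ is nonconstant. For each $j\in I$, the line $F_j$ is annihilated by the nonzero flat subbundle $K_j^\perp\subset F_{-j}$. So the period map sends $\Delta$ into a product of $m$ hyperplanes. Since $m\ge b$, this contradicts Corollary \ref{disc}, and the claim follows.

As $\mathcal L$ is big, $\mathcal L^{\otimes c}\otimes(\det\omega)^{-1}$ has a nonzero section for some $c>0$. Almost all the lifts of the $z_\nu$ avoid its zero divisor. For these, (\ref{small}) gives
$$h_F(J_{s_\nu})\le c\sum_{j\in I}\deg\bar Q_j+O(1)\ll_\epsilon N_\nu^\epsilon ,$$
with constants independent of $\nu$. This contradicts the choice of the sequence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} Andr\'e, Y.: Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. Compositio Math. {\bf 82} (1992).

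\bibitem{BKU} Baldi, G., Klingler, B., Ullmo, E.: On the distribution of the Hodge locus. Invent. Math. {\bf 235} (2024).

\bibitem{BO} Berthelot, P., Ogus, A.: $F$-isocrystals and de Rham cohomology I. Invent. Math. {\bf 72} (1983).

\bibitem{Bl} Blasius, D.: A $p$-adic property of Hodge classes on abelian varieties. In: Motives, Proc. Sympos. Pure Math. {\bf 55}, Part 2 (1994).

\bibitem{BCFN} Bl\'azquez-Sanz, D., Casale, G., Freitag, J., Nagloo, J.: A differential approach to Ax--Schanuel, I. arXiv:2102.03384.

\bibitem{Bo} Bost, J.-B.: P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres. Ast\'erisque {\bf 237} (1996).

\bibitem{CT} Cadoret, A., Tamagawa, A.: A uniform open image theorem for $\ell$-adic representations II. Duke Math. J. {\bf 162} (2013).

\bibitem{Da} Daw, C.: Unlikely intersections in Shimura varieties and beyond: a survey. arXiv:2506.02900.

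\bibitem{DO} Daw, C., Orr, M.: Unlikely intersections with $E\times\mathrm{CM}$ curves in $\mathcal A_2$. arXiv:1902.10483.

\bibitem{D1} Deligne, P.: Hodge cycles on abelian varieties. In: Lecture Notes in Math. {\bf 900}, Springer, 1982.

\bibitem{D2} Deligne, P.: Le lemme de Gabber. Ast\'erisque {\bf 127} (1985).

\bibitem{D3} Deligne, P.: Un th\'eor\`eme de finitude pour la monodromie. In: Discrete groups in geometry and analysis, Progr. Math. {\bf 67} (1987).

\bibitem{DM} Deligne, P., Mostow, G. D.: Monodromy of hypergeometric functions and non-lattice integral monodromy. Publ. Math. IH\'ES {\bf 63} (1986).

\bibitem{GH} Gao, Z., Habegger, P.: Heights in families of abelian varieties and the geometric Bogomolov conjecture. Ann. of Math. {\bf 189} (2019).

\bibitem{Ga} Gaudron, \'E.: Formes lin\'eaires de logarithmes effectives sur les vari\'et\'es ab\'eliennes. Ann. Sci. \'Ec. Norm. Sup. {\bf 39} (2006).

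\bibitem{HP} Habegger, P., Pila, J.: O-minimality and certain atypical intersections. Ann. Sci. \'Ec. Norm. Sup. {\bf 49} (2016).

\bibitem{K1} Katz, N. M.: Exponential sums and differential equations. Ann. of Math. Studies {\bf 124}, Princeton, 1990.

\bibitem{K2} Katz, N. M.: Convolution and equidistribution. Ann. of Math. Studies {\bf 180}, Princeton, 2012.

\bibitem{KM} Kim, W., Madapusi Pera, K.: 2-adic integral canonical models. Forum Math. Sigma {\bf 4} (2016).

\bibitem{Ki} Kisin, M.: Integral models for Shimura varieties of abelian type. J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{LV} Lawrence, B., Venkatesh, A.: Diophantine problems and $p$-adic period mappings. Invent. Math. {\bf 221} (2020).

\bibitem{LS} Loeser, F., Sabbah, C.: \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes. Comment. Math. Helv. {\bf 66} (1991).

\bibitem{MW} Masser, D., W\"ustholz, G.: Endomorphism estimates for abelian varieties. Math. Z. {\bf 215} (1994).

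\bibitem{Or} Orr, M.: Unlikely intersections with Hecke translates of a special subvariety. J. Eur. Math. Soc. {\bf 23} (2021).

\bibitem{PST} Pila, J., Shankar, A. N., Tsimerman, J.: Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture. With an appendix by H. Esnault and M. Groechenig. arXiv:2109.08788.

\bibitem{Pi} Pink, R.: A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang. Preprint, 2005.

\bibitem{Ts} Tsimerman, J.: The Andr\'e--Oort conjecture for $\mathcal A_g$. Ann. of Math. {\bf 187} (2018).

\bibitem{Z1} Zarhin, Yu. G.: Non-isogenous superelliptic Jacobians. Math. Z. {\bf 253} (2006).

\bibitem{Z2} Zarhin, Yu. G.: The endomorphism rings of Jacobians of cyclic covers of the projective line. Math. Proc. Cambridge Philos. Soc. {\bf 136} (2004).

\bibitem{Z3} Zarhin, Yu. G.: Superelliptic Jacobians and central simple representations. arXiv:2305.12022.

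\end{thebibliography}
\end{document}
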